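\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Regular subalgebras without expectation]{Regular subalgebras of injective factors without a conditional expectation}
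\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Connes--Feldman--Weiss theorem, and with it the description of regular subalgebras of injective factors by amenable groupoids, fails without a conditional expectation. Every injective factor $M$ of type $\II_\infty$ or $\III$ contains a regular maximal abelian subalgebra $A$ such that no normalizing unitary, and no amenable group of normalizing unitaries, generates $M$ together with $A$. In type $\II_\infty$, the associated equivalence relation comes from a free measure preserving action of $\mathbb F_2$. We then determine the condition that replaces amenability. Up to taking the product with the hyperfinite $\II_1$ relation, an ergodic countable equivalence relation is associated with a regular maximal abelian subalgebra of $M$ if and only if it is reducible to $\mathbb R^{\N}/\ell^2$ on a conull set. For a free probability measure preserving action, this condition forces the acting group to have the Haagerup property.
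\end{abstract}

\maketitle

\section{Introduction}

The notions used below are defined in Section \ref{prelim}. All von Neumann algebras have separable predual. We write \emph{masa} for maximal abelian $*$-subalgebra and \emph{p.m.p.} for probability measure preserving.

\textit{Historical overview of regular subalgebras of injective factors:} Following Dixmier \cite{Di}, a subalgebra $B\subset M$ is called regular if its normalizer $\cN_M(B)$ generates $M$. A regular masa $A\subset M$ with a faithful normal conditional expectation is a Cartan subalgebra, and Feldman and Moore \cite{FM} described such inclusions by a countable nonsingular equivalence relation $\cR$ and a $2$-cocycle. When $M$ is an injective factor, the theorem of Connes, Feldman and Weiss \cite{CFW} has three conclusions:
\begin{enumerate}[(I)]
\item the relation $\cR$ is amenable;
\item $M$ is generated by $A$ and a single unitary $u\in\cN_M(A)$;
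\item all Cartan subalgebras of $M$ are conjugate by automorphisms.
\end{enumerate}
Ocneanu's theorem \cite{Oc} treats the opposite extreme, where $B$ is an irreducible subfactor. Popa, Shlyakhtenko and Vaes \cite{PSV} unified the two cases inside the hyperfinite $\II_1$ factor $R$: regular subalgebras with $B'\cap R=\mathcal Z(B)$ are classified by an amenable discrete measured groupoid. Chakraborty \cite{Ch} extended this to regular subalgebras with expectation of all injective factors, under a relative commutant condition on the continuous cores. The invariant is then an amenable groupoid together with its action on a field of flows. Masuda's classification of groupoid actions \cite{Ma} is closely related.

\textit{Subalgebras without expectation:} The expectation is automatic in a finite factor, but in an infinite factor it is an additional hypothesis. The masa $L^\infty[0,1]\subset\cB(L^2[0,1])$ is regular and has no normal expectation, so (III) cannot survive unchanged. More examples come from free actions of nondiscrete locally compact groups, and these reduce to countable relations by taking cross sections \cite{FHM}. Certain regular irreducible subfactors without expectation were recently classified by Nishihara \cite{Ni}, again in terms of amenable locally compact groups. One may therefore expect that (I) and (II) follow from regularity and injectivity alone. We show that both fail, and we identify what remains of (I).

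To state the results we need an equivalence relation that is defined without an expectation. Takesaki \cite{Ta63} associated one with every masa $L^\infty(X)\subset M$: decompose the commutant of $M$ into irreducible representations $\pi_x$, $x\in X$, and relate $x$ to $y$ when $\pi_x\cong\pi_y$. For a Cartan subalgebra this is the Feldman--Moore relation. Whenever it is a countable nonsingular relation, its full group is $\cN_M(A)/\mathcal U(A)$. See \cite{Br} for the case of finite von Neumann algebras.

\textit{First main theorem and a sketch of the proof:} In Section \ref{sectionexample} we prove the following.

\begin{namedtheorem}[Theorem A]
The hyperfinite $\II_\infty$ factor $M$ contains a regular masa $A$ with the following properties.
\begin{enumerate}[(i)]
\item The Takesaki relation of $A\subset M$ is the orbit relation of a free ergodic p.m.p.\ action of the free group $\mathbb F_2$, and $M$ is generated by $A$ and two normalizing unitaries.
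\item If a subgroup $G\subset\cN_M(A)$ is amenable as a discrete group, then $A$ is a Cartan subalgebra of $(A\cup G)''$, and $(A\cup G)''\neq M$. In particular, no single normalizing unitary generates $M$ together with $A$.
\end{enumerate}
Every injective factor of type $\III$ contains a regular masa that satisfies \textup{(ii)} and whose Takesaki relation is countable and nonamenable.
\end{namedtheorem}

A semifinite algebra has a faithful normal semifinite operator valued weight onto each of its masas \cite[Theorem 2.7]{HaOVW}. So the expectation in \cite{CFW} and \cite{Ch} cannot even be weakened to an operator valued weight.

We define $M$ as the commutant of a UHF algebra in a direct integral of irreducible representations. This makes $M$ injective and $A$ maximal abelian. The representations come from product states indexed by a profinite $\mathbb F_2$-space. The $n$-th tensor factor maps a finite graph of large girth into a sphere, in such a way that vertices at distance $m$ have inner product close to $p_n^m$, where $p_n\to1$.

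Two properties of the kernel $p^m$ on the tree then give the theorem. First, the vector at a vertex is close to a combination of vectors at arbitrarily distant vertices, with positive weights whose sum is much larger than $1$. This yields regularity. Second, once a base point of the tree is fixed, a measurement recovers a vertex from its vector up to a bounded error. Finite subrelations provide base points, and it follows that every hyperfinite subrelation acts as it does in the regular representation.

\textit{Earlier work on pure states and Borel reducibility:} Our graphs are the $\Z/2$-homology covers used by Arzhantseva, Guentner and \v Spakula \cite{AGS}. Zheng \cite{Zh} recently used such covers to reduce a profinite orbit relation of $\mathbb F_2$ to $\mathbb R^{\N}/\ell^1$, and the proof of Proposition \ref{relation} is the same argument. The use of product states to encode $\mathbb R^{\N}/\ell^2$ in the spectrum of a UHF algebra appears in \cite{Fa}. Together these ideas produce a masa of an injective factor with nonamenable Takesaki relation, but they do not say what its normalizer generates. In the other direction, Lupini \cite[Theorem C]{Lu} showed that nonatomic ergodic p.m.p.\ actions of property (T) groups cannot be reduced to the spectrum of a nuclear $C^*$-algebra.

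\textit{Second main theorem and a sketch of the proof:} Call an equivalence relation $\cR$ on $(X,\mu)$ \emph{$\ell^2$-reducible} if there are a conull Borel set $X_0$ and a Borel map $f\colon X_0\to\mathbb R^{\N}$ such that
\[
(x,y)\in\cR\iff f(x)-f(y)\in\ell^2\qquad(x,y\in X_0).
\]
For countable relations, replacing $\ell^2$ by the finitely supported sequences gives hyperfiniteness \cite{DJK}. Let $\cR_0$ be the ergodic hyperfinite relation of type $\II_1$.

\begin{namedtheorem}[Theorem B]
For an ergodic countable nonsingular equivalence relation $\cR$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\cR$ is the Takesaki relation of a masa in some injective factor.
\item $\cR\times\cR_0$ is the Takesaki relation of a regular masa in some injective factor.
\item $\cR\times\cR_0$ is the Takesaki relation of a regular masa in every injective factor of type $\II_\infty$ or $\III$.
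\item $\cR$ is $\ell^2$-reducible.
\end{enumerate}
\end{namedtheorem}

The necessity of (iv) is proved in Section \ref{sectionnecessary}. We use square roots of density matrices as coordinates, and a compactness argument lets us choose the finite dimensional blocks on which they are computed. The same argument shows that a weak form of amenability does survive.

\begin{namedtheorem}[Corollary C]
Suppose that the orbit relation of a free ergodic p.m.p.\ action of an infinite countable group $\Lambda$ is the Takesaki relation of a masa in an injective factor. Then $\Lambda$ has the Haagerup property and the action does not have spectral gap.
\end{namedtheorem}

Thus a profinite action of $\mathbb F_2$ occurs, while its Bernoulli actions do not.

\textit{Model subalgebras:} The sufficiency of (iv) is proved in Section \ref{sectionmodels}, where we make a masa regular by twisting each tensor factor with an independent Pauli matrix. These models also show how far (III) fails.

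\begin{namedtheorem}[Corollary D]
\begin{enumerate}[(i)]
\item In each injective factor of type $\II_\infty$ or $\III$, every nonatomic ergodic hyperfinite relation, of any type and with any associated flow, is the Takesaki relation of a regular masa.
\item The hyperfinite $\II_\infty$ factor contains two regular masas that have isomorphic countable Takesaki relations and are not conjugate by an automorphism.
\end{enumerate}
\end{namedtheorem}

We do not know whether the factor $\cR_0$ can always be removed from Theorem B when $\cR$ has infinite classes. Theorem A shows that it sometimes can. We do not treat Takesaki relations with uncountable classes.

\section{Preliminaries}\label{prelim}

\subsection{Injective factors and the Takesaki relation}

We use the following consequences of the classification of injective factors \cite{Co,Kr,Ha87}. Every injective factor of type $\III$ is isomorphic to $L(\cR_1)$ for an ergodic hyperfinite relation $\cR_1$. Every injective factor of type $\II_\infty$ or $\III$ tensorially absorbs $R\ot\cB(\ell^2)$. Every infinite injective factor contains a weakly dense copy of $\bigotimes_n M_2(\mathbb C)$ \cite{EW}. We also recall that a countable nonsingular relation is amenable if and only if it is hyperfinite, if and only if it is generated by one transformation \cite{CFW}. Orbit relations of countable amenable groups have these properties, and those of free p.m.p.\ actions of nonamenable groups do not.

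Let $A=L^\infty(X,\mu)\subset M\subset\cB(H)$, where $(X,\mu)$ is a standard probability space, and write $H=\int^\oplus H_x\,d\mu(x)$. Choose a separable unital weakly dense $C^*$-subalgebra $C\subset M'$ and disintegrate its representation as $\int^\oplus\pi_x\,d\mu(x)$. Then $A$ is a masa of $M$ if and only if almost every $\pi_x$ is irreducible \cite[Section IV.8]{TaI}. Conversely, every measurable field $(\pi_x)$ of irreducible representations of a separable unital $C^*$-algebra $C$ defines a masa
\[
A=L^\infty(X,\mu)\subset M=\pi(C)',\qquad \pi=\int^\oplus\pi_x\,d\mu(x).
\]
If $C$ is UHF, then $M$ is injective.

\begin{definition}
The \emph{Takesaki relation} of a masa $A\subset M$ is $\{(x,y)\mid\pi_x\cong\pi_y\}$. Two relations are identified if they agree on a conull subset of $X$.
\end{definition}

This does not depend on the choices. If $C\subset C_1\subset M'$ with $C_1$ separable, each element of $C_1$ is, almost everywhere, the fiberwise strong limit of a bounded sequence in $C$. So $C$ and $C_1$ have the same intertwiners on a conull set. Passing from $H$ to $H\otimes\ell^2$ does not change the relation, and after doing so all faithful normal representations of $M$ are unitarily equivalent. The Takesaki relation of a tensor product of masas is the product of their Takesaki relations, and a tensor product of regular masas is regular.

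\begin{lemma}\label{normalizer}
Let $A\subset M$ be a masa whose Takesaki relation is a countable nonsingular relation $\cR$.
\begin{enumerate}[(i)]
\item The action on $A$ identifies $\cN_M(A)/\mathcal U(A)$ with the full group $[\cR]$. If $\cR$ is ergodic, then $M$ is a factor.
\item If $M$ is injective and $A$ is a Cartan subalgebra, then $\cR$ is hyperfinite.
\end{enumerate}
\end{lemma}

\begin{proof}
A unitary on $H$ that normalizes $A$ and induces $\phi$ on $X$ is given by a measurable field of unitaries $H_x\to H_{\phi(x)}$. It lies in $M$ exactly when these intertwine $\pi_x$ and $\pi_{\phi(x)}$. For $\phi\in[\cR]$, such intertwiners can be chosen measurably. The center of $M$ consists of $\cR$-invariant elements of $A$. This proves (i). In (ii), it follows from (i) that $\cR$ is the Feldman--Moore relation, and \cite{CFW} applies.
\end{proof}

For a subrelation $\cS\subset\cR$, let $M_\cS$ be the von Neumann algebra generated by the normalizing unitaries that induce elements of $[\cS]$. If a countable group $G\subset\cN_M(A)$ has orbit relation $\cS$, then $(A\cup G)''=M_\cS$, because each element of $[\cS]$ is piecewise given by $G$.

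\subsection{Fields of product states}\label{productfields}

Let $\cR$ be countable and nonsingular. We say that a field $(\pi_x,H_x)$ is \emph{constant along $\cR$} if $H_x=H_y$ and $\pi_x=\pi_y$ for $(x,y)\in\cR$, compatibly with the measurable structure. For $\phi\in[\cR]$, the formula
\[
(u_\phi\zeta)(x)=\Big(\frac{d\phi_*\mu}{d\mu}(x)\Big)^{1/2}\zeta(\phi^{-1}(x))
\]
then defines an element of $\cN_M(A)$. The commutant of $A\cup\{u_\phi\mid\phi\in[\cS]\}$ consists of the bounded measurable fields $T_x\in\cB(H_x)$ with $T_x=T_y$ for almost all $(x,y)\in\cS$. An example is the Cartan inclusion $L^\infty(X)\subset L(\cR)$ acting on $L^2(\cR)=\int^\oplus\ell^2([x]_\cR)\,d\mu(x)$. Its Takesaki relation is $\cR$, and the $u_\phi$ are the canonical unitaries.

Our main examples arise as follows. Let $V_n$, $n\geq1$, be finite dimensional Hilbert spaces and let $\xi_n\colon X\to V_n$ be Borel fields of unit vectors. Put $C=\bigotimes_n\cB(V_n)$, and let $\pi_x$ be its irreducible representation on the infinite tensor product $H_x=\bigotimes_n(V_n,\xi_n(x))$. We write
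\[
V_{<n}=V_1\otimes\dots\otimes V_{n-1},\qquad \Xi_n(x)=\xi_n(x)\otimes\xi_{n+1}(x)\otimes\cdots.
\]
The sections $x\mapsto\eta\otimes\Xi_n(x)$, $\eta\in V_{<n}$, define the measurable structure. By von Neumann's criterion for infinite tensor products,
\begin{equation}\label{vN}
\pi_x\cong\pi_y\iff\sum_n\big(1-|\langle\xi_n(x),\xi_n(y)\rangle|\big)<\infty.
\end{equation}
If $\sum_n|1-\langle\xi_n(x),\xi_n(y)\rangle|<\infty$ for all $(x,y)\in\cR$, then the field is constant along $\cR$.

\section{A regular masa that is not singly generated by its normalizer}\label{sectionexample}

In this section $\Gamma=\mathbb F_2$, with free generators $a,b$ and word length $|g|$. We use the tree metric $d(g,h)=|gh^{-1}|$ and write $B_r$ for the ball of radius $r$ around $e$. The number
\[
(g|h)=\tfrac12\big(|g|+|h|-d(g,h)\big)
\]
is the length of the longest common terminal segment of the reduced words $g$ and $h$.

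We need three lemmas about finite configurations. The first is a sampled version of the wall embedding of a homology cover in \cite{AGS}. The sampling gives (iii), which will determine the type of the factor.

\begin{lemma}\label{cover}
Let $Z$ be a finite transitive $\Gamma$-set, $0<p<1$, $\delta>0$ and $L\in\N$. There are a finite transitive $\Gamma$-set $\hat Y$, an equivariant map $\hat Y\to Z$, an integer $D\geq2$ and unit vectors $\xi(x)\in\mathbb R^D$, $x\in\hat Y$, with the following properties.
\begin{enumerate}[(i)]
\item No element of $B_L\setminus\{e\}$ has a fixed point in $\hat Y$.
\item There are integers $w(x,y)\geq0$ such that $|\langle\xi(x),\xi(y)\rangle-p^{w(x,y)}|\leq\delta$ for all $x,y$. If $g\in B_L$, then $w(gx,x)=|g|$. If $w(x,y)\leq L$, then $y=gx$ for some $g$ with $|g|=w(x,y)$.
\item The mean of the rank one projections $\xi(x)\xi(x)^*$ over each fiber of $\hat Y\to Z$ is $D^{-1}1$.
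\end{enumerate}
\end{lemma}

\begin{proof}
By residual finiteness, there are arbitrarily large finite transitive $\Gamma$-sets $Y\to Z$ in which no element of $B_L\setminus\{e\}$ has a fixed point. Let $E=Y\times\{a,b\}$, where the edge $(y,s)$ joins $y$ to $sy$, and let $\partial\colon(\Z/2)^E\to(\Z/2)^Y$ be the boundary map. Fix $y_0\in Y$ and put
\[
\hat Y=\{(y,v)\in Y\times(\Z/2)^E\mid\partial v=y+y_0\},\qquad s\cdot(y,v)=(sy,v+(y,s))
\]
for $s\in\{a,b\}$. This action is transitive, since $\ker\partial$ is spanned by closed paths at $y_0$. It satisfies (i) because $Y$ does.

Let $w((y,v),(y',v'))$ be the number $|v+v'|$ of edges in $v+v'$. A reduced word of length at most $L$ traces a simple path in $Y$, so $w(gx,x)=|g|$ for $g\in B_L$. Conversely, if $|v+v'|\leq L$, then $v+v'$ contains no cycle and has boundary $y+y'$. It is therefore a simple path from $y$ to $y'$, possibly empty, and the word read along it maps $(y,v)$ to $(y',v')$.

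Put $D=|E|^2$. Choose $\omega_1,\dots,\omega_D\in(\Z/2)^E$ at random, with independent coordinates that equal $1$ with probability $(1-p)/2$. The expectation of $(-1)^{\omega_j\cdot v}$ is $p^{|v|}$. By Hoeffding's inequality, we have
\[
\Big|\frac1D\sum_j(-1)^{\omega_j\cdot v}-p^{|v|}\Big|\leq\delta\quad\text{for all }v\in(\Z/2)^E
\]
outside an event of probability at most $2^{|E|+1}e^{-D\delta^2/2}$.

Suppose that $\omega_i$ and $\omega_j$ agree on $\ker\partial$, where $i\neq j$. Given $\omega_j$ and the values of $\omega_i$ on a spanning tree, this prescribes $\omega_i$ on the remaining $|E|-|Y|+1>|E|/2$ edges. So the probability that this happens for some $i\neq j$ is at most $D^2((1+p)/2)^{|E|/2}$.

For large $Y$ we can avoid both exceptional events. Put $\xi(y,v)=D^{-1/2}((-1)^{\omega_j\cdot v})_j$. Then (ii) holds. The fibers of $\hat Y\to Y$ are cosets of $\ker\partial$, so (iii) follows from the orthogonality of distinct characters of $\ker\partial$.
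\end{proof}

The second lemma will give regularity.

\begin{lemma}\label{words}
Let $Z$ be a finite transitive $\Gamma$-set and $9/10\leq p<1$. There is $\ell\in\N$ such that for all $z,z'\in Z$ there is a nonempty set $F\subset B_\ell$ with $gz=z'$ for all $g\in F$ and
\[
\frac1{|F|^2}\sum_{g,h\in F}p^{-2(g|h)}\leq1+3(1-p),
\]
and such that the same inequality holds for $F^{-1}$.
\end{lemma}

\begin{proof}
Choose $N\geq1$ such that $a^N$ and $b^N$ act trivially on $Z$, and put $k=2N+|Z|$. Let $S$ be the set of reduced words of length $m\geq1$. For $s\in S$, choose a reduced word $h$ with $|h|\leq|Z|$ and $hsz=sz'$. Then choose first $c$ and next $c'$ in $\{a^{\pm N},b^{\pm N}\}$ so that the word
\[
g_s=s^{-1}c'hcs
\]
is reduced. Each choice excludes at most two of the four possibilities. We have $g_sz=z'$ and $|g_s|\leq2m+k$. Put $F=\{g_s\mid s\in S\}$.

Both $g_s$ and $g_s^{-1}$ end with $s$. Hence $(g_s|g_t)=(g_s^{-1}|g_t^{-1})=(s|t)$ for $s\neq t$. The proportion of pairs in $S\times S$ with $(s|t)\geq j$ is at most $3^{-j}$, and $|S|\geq3^m$. So for both $F$ and $F^{-1}$, the mean in the statement is at most
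\[
1+\sum_{j\geq1}3^{-j}\big(p^{-2j}-p^{-2j+2}\big)+3^{-m}p^{-2(2m+k)}
=1+\frac{1-p^2}{3p^2-1}+p^{-2k}(3p^4)^{-m}.
\]
The middle term on the right is at most $2(1-p)$. Since $3p^4>1$, the last term is at most $1-p$ for large $m$. Take $\ell=2m+k$.
\end{proof}

The third lemma provides the measurement. It rests on a well known realization of Haagerup's kernel $p^{d(g,h)}$ \cite{Ha79} inside $\ell^2(\Gamma)$, compare \cite{PySz}.

\begin{lemma}\label{measurement}
Let $0<p<1$, $r,L\in\N$ and $\varepsilon>0$. There is $\delta>0$ with the following property. If $(\xi_g)_{g\in B_L}$ are unit vectors in a Hilbert space $V$ with $|\langle\xi_g,\xi_h\rangle-p^{d(g,h)}|\leq\delta$, then there are positive operators $(P_h)_{h\in B_L}$ on $V$ with $\sum_hP_h\leq1$ and
\[
\sum_{h\in B_L,\ d(h,g)\leq r}\langle P_h\xi_g,\xi_g\rangle\geq1-p^{2r}-\varepsilon\qquad(g\in B_L).
\]
\end{lemma}

\begin{proof}
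Let $(e_h)$ be the canonical basis of $\ell^2(B_L)$. If $e=g_0,g_1,\dots,g_m=g$ is the geodesic from $e$ to $g$, put
\[
\zeta_g=p^me_{g_0}+\sqrt{1-p^2}\sum_{i=1}^mp^{m-i}e_{g_i}.
\]
These are unit vectors. If the geodesics to $g$ and $h$ separate at $k$, then $\langle\zeta_g,\zeta_h\rangle=p^{d(g,k)+d(h,k)}\|\zeta_k\|^2=p^{d(g,h)}$. The part of $\zeta_g$ supported at distance more than $r$ from $g$ has squared norm at most $p^{2r}$.

Define operators on $\ell^2(B_L)$ by $\Theta e_g=\xi_g$ and $\Theta_0e_g=\zeta_g$, with polar decompositions $U|\Theta|$ and $U_0|\Theta_0|$. The contraction $W=U_0U^*$ satisfies $\|W\xi_g-\zeta_g\|\leq\||\Theta|-|\Theta_0|\|$. The operators $|\Theta|$ and $|\Theta_0|$ are the square roots of the two Gram matrices, so this is at most $\varepsilon/2$ when $\delta$ is small enough. Take $P_h=W^*e_he_h^*W$.
\end{proof}

We now construct the masa. The order of the choices matters. Start with a one point space $X_0$, with $p_1=9/10$, $\ell_0=1$, $\varepsilon_0=1/4$, and with $r_1\in\N$ such that $p_1^{r_1}\leq1/4$. Step $n\geq1$ has four parts.
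\begin{enumerate}
\item Take $\ell_n\geq\ell_{n-1}$ as in Lemma \ref{words} for $X_{n-1}$ and $p_n$. Put
\[
\varepsilon_n=\min\{\varepsilon_{n-1}/2,\ (1-p_n)p_n^{2\ell_n}/16\}.
\]
\item Choose $p_{n+1}\in[p_n,1)$ with $2\ell_n(1-p_{n+1})\leq\varepsilon_n$. Then choose an integer $r_{n+1}>\max\{r_n,\ell_n\}$ with $p_{n+1}^{r_{n+1}}\leq4^{-n-1}$.
\item Take $\delta_n\leq\varepsilon_n$ as in Lemma \ref{measurement} for $p=p_n$, $r=r_n$, $L=r_{n+1}$ and $\varepsilon=4^{-n}$.
\item Apply Lemma \ref{cover} to $X_{n-1}$, $p_n$, $\delta_n$ and $L=2r_{n+1}$. This gives $X_n\to X_{n-1}$ and vectors $\xi_n\colon X_n\to V_n=\mathbb C^{D_n}$.
\end{enumerate}
Let $(X,\mu)$ be the inverse limit of the sets $X_n$ with their uniform measures. The action of $\Gamma$ on $X$ is free, ergodic and p.m.p. Denote its orbit relation by $\cR$, and write $x_n\in X_n$ for the coordinates of $x\in X$. We view $\xi_n$ as a function on $X$ and form $A\subset M=\pi(C)'$ as in Section \ref{productfields}. By construction,
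\begin{equation}\label{local}
\big|\langle\xi_n(gx),\xi_n(x)\rangle-p_n^{|g|}\big|\leq\delta_n\qquad(|g|\leq2r_{n+1}).
\end{equation}

\begin{proposition}\label{relation}
The field $(\pi_x)$ is constant along $\cR$, and the Takesaki relation of $A\subset M$ is $\cR$. Moreover $\pi(C)''\cong R$.
\end{proposition}

\begin{proof}
Fix $g\in\Gamma$. For large $n$, \eqref{local} gives $|1-\langle\xi_n(gx),\xi_n(x)\rangle|\leq|g|(1-p_n)+\delta_n$, which is summable. So the field is constant along $\cR$.

Suppose that $\pi_x\cong\pi_y$. By \eqref{vN}, $|\langle\xi_n(x),\xi_n(y)\rangle|>1/2$ for large $n$. Since $\delta_n\leq1/4$ and $p_n^{r_n}\leq1/4$, Lemma \ref{cover}(ii) gives $y_n=g_nx_n$ with $|g_n|<r_n$. The element $g_n^{-1}g_{n+1}$ fixes $x_n$ and has length less than $2r_{n+1}$, so it is trivial. Hence $g_n$ is eventually equal to a fixed $g$, and $y=gx$.

Let $\tau$ be the trace on $C$ and view $\Xi_1$ as a vector of $H$. Applying Lemma \ref{cover}(iii) successively to $x_n,x_{n-1},\dots,x_1$, we get $\langle\pi(c)\Xi_1,\Xi_1\rangle=\tau(c)$ for $c\in\cB(V_1)\otimes\dots\otimes\cB(V_n)$, and hence for all $c\in C$. The span of $A\pi(C)\Xi_1$ is dense in $H$, and $A\subset\pi(C)'$. So $\pi(C)''$ acts faithfully on the closure of $\pi(C)\Xi_1$, where it is a copy of $R$.
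\end{proof}

Let $\cK_n\subset H$ be the space of sections $x\mapsto\eta(x_{n-1})\otimes\Xi_n(x)$, where $\eta\colon X_{n-1}\to V_{<n}$. These subspaces increase with $n$, and their union is dense.

\begin{proposition}\label{regular}
We have $M=(A\cup\{u_a,u_b\})''$. In particular, $A$ is regular.
\end{proposition}

\begin{proof}
Let $T$ be a contraction that commutes with $A$, $u_a$ and $u_b$. Thus $T=(T_x)$ with $T_{gx}=T_x$ almost everywhere. We must show that $T\in\pi(C)''$.

Fix $n$ and abbreviate $p=p_n$, $\ell=\ell_n$ and $\Xi=\Xi_n$. If $|g|\leq2\ell$ and $i>n$, then \eqref{local} gives $|1-\langle\xi_i(gx),\xi_i(x)\rangle|\leq\varepsilon_{i-1}+\varepsilon_i$. The sum of these bounds over $i>n$ is at most $3\varepsilon_n$. Therefore
\begin{equation}\label{tail}
\big|\langle\Xi(gx),\Xi(x)\rangle-p^{|g|}\big|\leq4\varepsilon_n\qquad(|g|\leq2\ell).
\end{equation}

Let $z,z'\in X_{n-1}$, take $F$ as in Lemma \ref{words}, and put $c_g=p^{-|g|}/|F|$ for $g\in F$. We claim that, for all $x\in X$,
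\begin{equation}\label{amplified}
\Big\|\sum_{g\in F}c_g\,\Xi(gx)-\Xi(x)\Big\|\leq2\sqrt{1-p},\qquad
\Big\|\sum_{g\in F}c_g\,\Xi(g^{-1}x)-\Xi(x)\Big\|\leq2\sqrt{1-p}.
\end{equation}
If the inner products $\langle\Xi(gx),\Xi(hx)\rangle$ were exactly $p^{d(g,h)}$, the square of the first norm would be
\[
\frac1{|F|^2}\sum_{g,h\in F}p^{-|g|-|h|+d(g,h)}-2+1=\frac1{|F|^2}\sum_{g,h\in F}p^{-2(g|h)}-1\leq3(1-p).
\]
The absolute values of the coefficients add up to at most $2p^{-\ell}$. By \eqref{tail}, the true value therefore differs from this one by at most $16p^{-2\ell}\varepsilon_n\leq1-p$. The second norm is estimated in the same way, using $F^{-1}$.

Put $X^z=\{x\mid x_{n-1}=z\}$, and define a contraction $T_n(z)\in\cB(V_{<n})$ by
\[
\langle T_n(z)\eta,\eta'\rangle=\frac1{\mu(X^z)}\int_{X^z}\langle T_x(\eta\otimes\Xi(x)),\eta'\otimes\Xi(x)\rangle\,d\mu(x).
\]
Every $g\in F$ maps $X^z$ onto $X^{z'}$ and preserves $\mu$. Since $T_{gx}=T_x$, we have
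\begin{multline*}
\sum_{g\in F}c_g\int_{X^z}\langle T_x(\eta\otimes\Xi(gx)),\eta'\otimes\Xi(x)\rangle\,d\mu(x)\\
=\sum_{g\in F}c_g\int_{X^{z'}}\langle T_y(\eta\otimes\Xi(y)),\eta'\otimes\Xi(g^{-1}y)\rangle\,d\mu(y).
\end{multline*}
Apply the first estimate in \eqref{amplified} on the left and the second on the right. This gives
\[
\|T_n(z)-T_n(z')\|\leq4\sqrt{1-p_n}\qquad(z,z'\in X_{n-1}).
\]

Fix one $z'$ and view $S_n=T_n(z')$ as a contraction in $C$. The compression of $T-\pi(S_n)$ to $\cK_n$ is $\bigoplus_z(T_n(z)-S_n)$, which has norm at most $4\sqrt{1-p_n}$. Since $p_n\to1$, we conclude that $\pi(S_n)\to T$ weakly.
\end{proof}

To treat type $\III$ at the same time, let $\cR_1$ be an ergodic hyperfinite relation on $(X',\mu')$, where $X'$ may be a point. Put
\[
\bar A=A\ot L^\infty(X')\subset\bar M=M\ot L(\cR_1).
\]
This is a regular masa with Takesaki relation $\bar\cR=\cR\times\cR_1$ on $(\bar X,\bar\mu)=(X\times X',\mu\times\mu')$. It acts on $\bar H=H\otimes L^2(\cR_1)$. The fiber at $\bar x=(x,x')$ is $H_x\otimes\ell^2([x']_{\cR_1})$, and this field is constant along $\bar\cR$.

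\begin{proposition}\label{cartanpieces}
For every hyperfinite subrelation $\cS\subset\bar\cR$, the inclusion $\bar A\subset\bar M_\cS$ is isomorphic to the Cartan inclusion $\bar A\subset L(\cS)$.
\end{proposition}

\begin{proof}
Since the action is free, the metric $d$ transfers to every $\Gamma$-orbit in $X$.

\textit{Step 1: locating a point from a base point.} For $y\in X$, apply Lemma \ref{measurement} to the vectors $(\xi_i(gy))_{g\in B_{r_{i+1}}}$. We get operators $P_i(y,h)\in\cB(V_i)$, $h\in B_{r_{i+1}}$, which we choose to depend only on $y_i$ and $h$. They satisfy
\begin{equation}\label{onelevel}
\sum_{h\,:\,d(hy,x)\leq r_i}\langle P_i(y,h)\xi_i(x),\xi_i(x)\rangle\geq1-2\cdot4^{-i}\qquad\text{if }d(x,y)\leq r_{i+1}.
\end{equation}
For $n\leq N$, $o\in X$ and $y\in\Gamma o$, define an element of $\cB(V_n\otimes\dots\otimes V_N)\subset C$ by
\[
Q_{n,N}(o,y)=\sum P_n(h_{n+1}\cdots h_No,h_n)\otimes\dots\otimes P_{N-1}(h_No,h_{N-1})\otimes P_N(o,h_N).
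\]
The sum is over all $h_i\in B_{r_{i+1}}$ with $h_n\cdots h_No=y$. In words, we measure level $N$ first, and each outcome is the base point for the level below. These operators are positive, and $\sum_yQ_{n,N}(o,y)\leq1$.

Suppose that $d(x,o)\leq r_{N+1}$. Keep only the terms with $d(h_i\cdots h_No,x)\leq r_i$ for every $i$. Summing over $h_n$, then over $h_{n+1}$, and so on, and using \eqref{onelevel} each time, we get for all $\eta\in V_{<n}$ that
\begin{equation}\label{decode}
\sum_{d(y,x)\leq r_n}\big\langle\pi_x(Q_{n,N}(o,y))(\eta\otimes\Xi_n(x)),\eta\otimes\Xi_n(x)\big\rangle\geq(1-3\cdot4^{-n})\|\eta\|^2.
\end{equation}

\textit{Step 2: an $\cS$-invariant measurement.} Fix $n$, and write $\cS$ as an increasing union of finite Borel relations $\cS_k$. Choose a point of each $\cS_k$-class in a Borel way, and let $o$ be its first coordinate. Let $N\geq n$ be minimal such that all first coordinates of the class lie within distance $r_{N+1}$ of $o$. For $\bar x=(x,x')$ in this class and $y\in\Gamma x$, put $Q^k(\bar x,y)=\pi_x(Q_{n,N}(o,y))$. This depends on $\bar x$ only through its $\cS_k$-class.

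Pass to a subsequence along which, for each $g\in\Gamma$, the fields $\bar x\mapsto Q^k(\bar x,gx)$ converge weakly as decomposable operators. We obtain positive operators $Q(\bar x,y)\in\cB(H_x)$, $y\in\Gamma x$, such that almost everywhere:
\begin{enumerate}[(a)]
\item $\sum_yQ(\bar x,y)\leq1$;
\item $Q(\bar x,y)=Q(\bar w,y)$ whenever $(\bar x,\bar w)\in\cS$;
\item inequality \eqref{decode} holds with $Q(\bar x,y)$ in place of $\pi_x(Q_{n,N}(o,y))$.
\end{enumerate}
Indeed, (a) and (c) are weakly closed conditions, the sum in (c) being finite. For (b), cover $\cS$ by countably many graphs of partial Borel bijections, each contained in some $\cS_k$ and acting on the first coordinate by a fixed element of $\Gamma$. Invariance under such a nonsingular map is also weakly closed.

\textit{Step 3: comparison with the regular representation.} We have $\ell^2([\bar x]_{\bar\cR})=\ell^2(\Gamma x)\otimes\ell^2([x']_{\cR_1})$. Put
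\[
\widetilde H=\int^\oplus\ell^2([\bar x]_{\bar\cR})\otimes H_x\,d\bar\mu(\bar x).
\]
The fibers are constant along $\bar\cR$, so $\bar A$ and the unitaries $u_\phi$ act on $\widetilde H$. Write the fiber at $\bar x$ as $\bigoplus_{(y,y')\in[\bar x]}H_y$ and choose a measurable field of unitaries $H_y\to\ell^2$. This identifies the action with the regular representation on $L^2(\bar\cR)\otimes\ell^2$.

Define $W_n\colon\bar H\to\widetilde H$ by
\[
(W_n\zeta)(\bar x)=\sum_{y\in\Gamma x}e_y\otimes\big(Q(\bar x,y)^{1/2}\otimes1\big)\zeta(\bar x).
\]
By (a), $W_n$ is a contraction. By (b), it intertwines $\bar A$ and the $u_\phi$, $\phi\in[\cS]$. By (c), $\|W_n\zeta\|^2\geq(1-3\cdot4^{-n})\|\zeta\|^2$ for $\zeta\in\cK_n\otimes L^2(\cR_1)$. Hence $\|W_n\zeta\|\to\|\zeta\|$ for every $\zeta\in\bar H$, and $\bigoplus_n2^{-n}W_n$ is an injective intertwiner.

Its polar decomposition shows that the representation of $\bar A$ and $(u_\phi)_{\phi\in[\cS]}$ on $\bar H$ is contained in a multiple of the regular representation. So there is a normal surjective homomorphism $L(\cS)\to\bar M_\cS$ that is the identity on $\bar A$. It is injective because the center of $L(\cS)$ lies in $\bar A$.
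\end{proof}

\begin{proof}[Proof of Theorem A]
The relation $\bar\cR$ is not hyperfinite, since it contains the orbit relation of a free p.m.p.\ action of $\Gamma$ on $\bar X$. By Lemma \ref{normalizer}(ii), $\bar A$ is not a Cartan subalgebra of $\bar M$.

By Proposition \ref{relation}, $M$ is an injective factor of type $\II$. It is not finite, for otherwise $A$ would be a Cartan subalgebra by Proposition \ref{regular}. So $M$ is the hyperfinite $\II_\infty$ factor, and these two propositions give (i).

Let $G\subset\cN_{\bar M}(\bar A)$ be amenable. Replacing $G$ by a strongly dense countable subgroup, we may assume that it is countable. Its orbit relation $\cS\subset\bar\cR$ is hyperfinite. By Proposition \ref{cartanpieces}, $\bar A$ is a Cartan subalgebra of $(\bar A\cup G)''=\bar M_\cS$, and so this algebra differs from $\bar M$. Taking $X'$ to be a point gives (ii). Taking $\cR_1$ of type $\III$ gives the last assertion, since then $\bar M\cong L(\cR_1)$.
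\end{proof}

\begin{remark}
Nonamenability also occurs for nonabelian subalgebras. If $N$ is any injective factor, then $B=A\ot N$ is regular in $M\ot N$, and its relative commutant is $\mathcal Z(B)=A$. A unitary that normalizes $B$ and induces $\phi$ on $X$ intertwines multiples of $\pi_x$ and $\pi_{\phi(x)}$. So the normalizer of $B$ induces exactly the nonamenable relation $\cR$ on the center.
\end{remark}

\section{Takesaki relations of masas in injective factors}\label{sectionnecessary}

We now prove that a countable Takesaki relation in an injective factor is $\ell^2$-reducible. Regularity is not needed for this.

\begin{proposition}\label{necessary}
Let an ergodic countable nonsingular relation $\cR$ on $(X,\mu)$ be the Takesaki relation of a masa in an injective factor. After removing an invariant null set, there are $c_0>0$ and Borel maps $h_j$ from $X$ to finite dimensional real Hilbert spaces such that the kernels
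\[
\psi_J(x,y)=\sum_{j\geq J}\|h_j(x)-h_j(y)\|^2
\]
have the following properties.
\begin{enumerate}[(i)]
\item $\psi_1(x,y)<\infty$ if and only if $(x,y)\in\cR$. In particular, $\cR$ is $\ell^2$-reducible.
\item If $\cR$ is p.m.p., then $\{y\mid\psi_J(x,y)\leq c_0\}$ is finite for all $x$ and $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
After amplifying the representation, $M'$ is an infinite injective factor, so we may take $C=\bigotimes_nM_2(\mathbb C)$. A measurable field of unit vectors gives a Borel family of pure states $\omega_x$ on $C$, with GNS representations $\pi_x$. We remove an invariant null set, so that $\pi_x\cong\pi_y$ exactly when $(x,y)\in\cR$.

For $n<m$, let $\Delta_{n,m}(x,y)$ be the norm of $\omega_x-\omega_y$ on the tensor factors $n+1,\dots,m$. Then $\Delta_n=\sup_m\Delta_{n,m}$ is the norm on the algebra $C_{>n}$ generated by all factors after the $n$-th. We have
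\begin{equation}\label{powers}
\Delta_n\downarrow0\ \text{ on }\cR,\qquad\Delta_n=2\ \text{ outside }\cR,
\end{equation}
compare \cite{Po}. Indeed, equivalent pure states are conjugate by a unitary of $C$, which is close to a unitary in the first $n$ factors when $n$ is large. For the second assertion, write $\pi_x=\mathrm{id}\otimes\pi_x'$ on $\mathbb C^{2^n}\otimes H_x'$, with $\pi'_x$ an irreducible representation of $C_{>n}$. If $\pi_x\not\cong\pi_y$, then $\pi'_x$ and $\pi'_y$ are disjoint.

Integrating against a probability measure on $\cR$ in its natural measure class, we find $n_1<n_2<\cdots$ with $\sum_j\Delta_{n_j}<\infty$ almost everywhere on $\cR$. After removing another invariant null set, this holds everywhere on $\cR$.

\textit{Step 1: a uniformly separated set.} The map $x\mapsto\omega_x$ is countable-to-one. Fix a compatible Polish topology on $X$. By the theorems of Lusin--Novikov and Lusin, there is a compact set $K_0$ of positive measure on which this map is injective and weak$^*$ continuous.

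Each nonempty set $[x]_\cR\cap K_0$ is complete for the metric $\Delta_0$. Indeed, the norm limit of a Cauchy sequence of these states has the form $\omega_y$ with $y\in K_0$ by compactness, and $y\in[x]_\cR$ by \eqref{powers}. Being countable and complete, the set has an isolated point. Hence the Borel sets
\[
I_\varepsilon=\{x\in K_0\mid\Delta_0(x,y)\geq\varepsilon\text{ for all }y\in[x]_\cR\cap K_0,\ y\neq x\}
\]
together meet every class that meets $K_0$. By nonsingularity, we can fix $0<\varepsilon\leq1$ with $\mu(I_\varepsilon)>0$. Distinct points of $I_\varepsilon$ are at $\Delta_0$-distance at least $\varepsilon$.

\textit{Step 2: finite balls.} Put $c=\varepsilon^2/18$. We claim that for all $x$ and $n$, only finitely many $y\in I_\varepsilon$ satisfy $\Delta_n(x,y)\leq c$.

For such a point $y$, the state $\omega_y$ is given by a unit vector $\zeta_y\in\mathbb C^{2^n}\otimes H'_x$. Let $P\in\cB(H'_x)$ be a finite rank projection such that $1\otimes P$ fixes the vector of $\omega_x$. By Kaplansky density, the two vector states are at distance $\Delta_n(x,y)$ on $1\otimes\cB(H'_x)$. So $\|\zeta_y-(1\otimes P)\zeta_y\|^2\leq c/2$.

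If there were infinitely many such $y$, two of the vectors $(1\otimes P)\zeta_y$ would be at distance less than $\sqrt{c/2}$. The corresponding points would satisfy $\Delta_0(y,y')\leq2\|\zeta_y-\zeta_{y'}\|<6\sqrt{c/2}=\varepsilon$, a contradiction.

\textit{Step 3: choice of finite blocks.} Write $\cR$ as a disjoint union of graphs $G_1,G_2,\dots$ of partial Borel maps. By Step 2, for each $x\in I_\varepsilon$ and each $j$, the pairs $(x,y)$ with $y\in I_\varepsilon$ and $\Delta_{n_j}(x,y)\leq c$ meet finitely many of the $G_i$. Discard subsets of $I_\varepsilon$ of small summable measures and apply Lusin's theorem to the partial maps and their domains. We find a compact set $K\subset I_\varepsilon$ of positive measure and integers $N_1\leq N_2\leq\cdots$ such that each $G_i\cap K^2$ is compact and
\[
F_j:=\{(x,y)\in K^2\mid\Delta_{n_j}(x,y)\leq c\}\subset G_1\cup\dots\cup G_{N_j}.
\]

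Fix a compatible metric on $K^2$. Choose $t_j\downarrow0$ such that the sets $G_i\cap K^2$, $i\leq N_{j+1}$, are at mutual distance more than $2t_j$. As $m\to\infty$, the compact sets $\{\Delta_{n_j,m}\leq c\}\cap K^2$ decrease to $F_j$. So for some $m_j>n_j$, the set $\{\Delta_{n_j,m_j}\leq c\}\cap K^2$ lies within distance $t_j$ of $F_j$. We claim that, for $(x,y)\in K^2$,
\begin{equation}\label{separation}
\Delta_{n_j,m_j}(x,y)\leq c\ \text{ for all }j\geq J\quad\Longrightarrow\quad(x,y)\in G_1\cup\dots\cup G_{N_J}.
\end{equation}
Indeed, for each $j\geq J$ the pair $(x,y)$ is within $t_j$ of some $G_{i_j}\cap K^2$ with $i_j\leq N_j$. The choice of $t_j$ forces $i_{j+1}=i_j$. Hence $(x,y)$ belongs to the compact set $G_{i_J}\cap K^2$.

\textit{Step 4: the reduction.} By ergodicity, we may assume that there is a Borel map $\rho\colon X\to K$ with $\rho(x)\in[x]_\cR$. Let $h_j(x)$ be the square root of the density matrix of $\omega_{\rho(x)}$ on the factors $n_j+1,\dots,m_j$, with the Hilbert--Schmidt norm. The Powers--St\o rmer inequalities \cite{PS} give
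\[
\tfrac14\Delta_{n_j,m_j}(\rho(x),\rho(y))^2\leq\|h_j(x)-h_j(y)\|^2\leq\Delta_{n_j}(\rho(x),\rho(y)).
\]
By the upper bound, $\psi_1$ is finite on $\cR$. Put $c_0=c^2/4$. By the lower bound and \eqref{separation}, $\psi_J(x,y)\leq c_0$ implies $(\rho(x),\rho(y))\in G_1\cup\dots\cup G_{N_J}$. This proves (i). If $\cR$ is p.m.p., then $\int_K|\rho^{-1}(y)|\,d\mu(y)=1$. So $\rho$ is finite-to-one outside an invariant null set, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Corollary C]
By Schoenberg's theorem, the functions
\[
\varphi_{J,t}(g)=\int_X\exp(-t\psi_J(gx,x))\,d\mu(x),\qquad J,t\in\N,
\]
are positive definite on $\Lambda$. By Proposition \ref{necessary}(i), they tend to $1$ pointwise as $J\to\infty$. By Proposition \ref{necessary}(ii) and freeness, $\limsup_{g\to\infty}\varphi_{J,t}(g)\leq e^{-tc_0}$. Enumerate $\Lambda$, and choose $J(t)$ such that $1-\varphi_{J(t),t}\leq2^{-t}$ on the first $t$ elements. Then $\sum_t(1-\varphi_{J(t),t})$ is a proper conditionally negative definite function. So $\Lambda$ has the Haagerup property.

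Suppose that the action has spectral gap. Then there are a finite set $S\subset\Lambda$ and $\kappa>0$ such that $\|\Phi-\int\Phi\|_2^2\leq\kappa\sum_{s\in S}\|\Phi-\Phi\circ s\|_2^2$ for every square integrable function $\Phi$ with values in a Hilbert space. Take $\Phi$ with
\[
\langle\Phi(x),\Phi(y)\rangle=\exp\Big(-\sum_{j=J}^m\|h_j(x)-h_j(y)\|^2\Big).
\]
For large $J$, we get $\|\int\Phi\|^2\geq1/2$ uniformly in $m$. Letting $m\to\infty$ gives $\iint e^{-\psi_J}\,d\mu\,d\mu\geq1/2$. But $\psi_J=\infty$ outside $\cR$, and $(\mu\times\mu)(\cR)=0$.
\end{proof}

\section{Model subalgebras}\label{sectionmodels}

We first realize an $\ell^2$-reducible relation in type $\II_\infty$.

\begin{proposition}\label{model}
Let $\cR$ be an ergodic countable nonsingular relation that is $\ell^2$-reducible. Then $\cR$ is the Takesaki relation of a masa in an injective factor. Moreover, $\cR\times\cR_0$ is the Takesaki relation of a regular masa $A$ in the hyperfinite $\II_\infty$ factor $M$, and $M=M_{\cS\times\cR_0}$ for every ergodic subrelation $\cS\subset\cR$.
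\end{proposition}

\begin{proof}
Let $f=(f_n)$ be a reduction. Choose integers $N_n\geq1$ with $\mu(|f_n|>N_n)\leq2^{-n}$ and truncate $f_n$ at $\pm N_n$. For almost every $x$, this changes only finitely many coordinates. Next replace the coordinate $f_n$ by $N_n^2$ copies of $f_n/N_n$, which preserves $\ell^2$-distances. After an affine change of scale, we may assume that every $f_n$ takes values in $[\pi/12,\pi/6]$.

Put $V_n=\mathbb C^2$ and $\xi_n(x)=(\cos f_n(x),\sin f_n(x))$. Then $\langle\xi_n(x),\xi_n(y)\rangle=\cos(f_n(x)-f_n(y))$. By Section \ref{productfields}, the resulting field $(\pi_x,H_x)$ is constant along $\cR$ and has Takesaki relation $\cR$. Together with Lemma \ref{normalizer}(i), this proves the first assertion.

For $(i,j)\in(\Z/2)^2$, put
\[
P(i,j)=\begin{pmatrix}0&1\\1&0\end{pmatrix}^i\begin{pmatrix}1&0\\0&-1\end{pmatrix}^j.
\]
If $(i,j)\neq0$, then $|\langle P(i,j)\xi_n(x),\xi_n(y)\rangle|$ is one of $\sin(s+t)$, $\cos(s+t)$ and $|\sin(s-t)|$, where $s=f_n(x)$ and $t=f_n(y)$. So it is at most $\sqrt3/2$.

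Let $\Omega=\prod_n(\Z/2)^2$ with its Haar measure, and let $\Omega_0=\bigoplus_n(\Z/2)^2$. The orbit relation of $\Omega_0$ on $\Omega$ is $\cR_0$. For $z\in\Omega$, put $\alpha_z=\bigotimes_n\Ad P(z_n)\in\operatorname{Aut}(C)$. For $g\in\Omega_0$, put $P(g)=\bigotimes_nP(g_n)\in C$. Consider the irreducible representations
\[
\pi_{x,z}=\pi_x\circ\alpha_z\quad\text{on }H_x,\qquad(x,z)\in X\times\Omega.
\]
Let $\pi$ be their direct integral and let $A=L^\infty(X\times\Omega)\subset M=\pi(C)'$. The representation $\pi_{x,z}$ comes from the product state with vectors $P(z_n)^*\xi_n(x)$. By \eqref{vN} and the bound $\sqrt3/2$, we have $\pi_{x,z}\cong\pi_{y,z'}$ exactly when $z-z'\in\Omega_0$ and $(x,y)\in\cR$. So the Takesaki relation is $\cR\times\cR_0$.

The mean of the automorphisms $\alpha_z$ is $c\mapsto\tau(c)1$. Hence, for square integrable sections $\eta,\eta'$ of $(H_x)$ and a character $\chi$ of $\Omega$,
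\[
\langle\pi(c)(\chi\eta),\chi\eta'\rangle=\tau(c)\langle\eta,\eta'\rangle\qquad(c\in C).
\]
The vectors $\chi\eta$ are total, and there are infinitely many orthonormal sections $\eta$. So $\pi$ is an infinite multiple of the GNS representation of $\tau$, and $M$ is the hyperfinite $\II_\infty$ factor.

The normalizer of $A$ contains the unitaries $u_\phi$, $\phi\in[\cS]$, acting on the variable $x$. It also contains the unitaries
\[
(v_g\zeta)(x,z)=\pi_x(P(g))\zeta(x,z-g),\qquad g\in\Omega_0.
\]
Let $T=(T_{x,z})$ commute with $A$ and with all these unitaries. For a character $\chi$ of $\Omega$, put $T_\chi(x)=\int_\Omega\chi(z)T_{x,z}\,dz$. Commutation with $v_g$ gives
\[
\Ad\pi_x(P(g))\big(T_\chi(x)\big)=\chi(g)T_\chi(x).
\]
There is a finite tensor product $P_\chi$ of the matrices $P(i,j)$ with $\alpha_z(P_\chi)=\chi(z)P_\chi$ for all $z$. The $P(g)$ span a dense subspace of $C$, and $\pi_x$ is irreducible. Therefore $T_\chi(x)=t_\chi(x)\pi_x(P_\chi)$ for scalars $t_\chi(x)$. Commutation with the $u_\phi$ makes $t_\chi$ an $\cS$-invariant function, so it is constant.

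The average of $T$ over the variables $z_{n+1},z_{n+2},\dots$ is thus $\pi(\sum_\chi t_\chi P_\chi)$, where $\chi$ runs over the characters of the first $n$ coordinates. These averages converge weakly to $T$, so $T\in\pi(C)''$. This proves that $M=M_{\cS\times\cR_0}$, and in particular that $A$ is regular.
\end{proof}

The next lemma lets us change the factor without changing the relation.

\begin{lemma}\label{typeIII}
Every injective factor $M$ of type $\III$ contains a regular masa with Takesaki relation $\cR_0$.
\end{lemma}

\begin{proof}
Every hyperfinite relation embeds in the relation of eventual equality on $(\Z/2)^{\N}$ \cite{DJK}, and $M$ is isomorphic to its amplifications. So $M$ is the von Neumann algebra of eventual equality for some quasi-invariant ergodic probability measure $\kappa_0$ on $(\Z/2)^{\N}$.

Let $Y=\prod_n(\Z/2)^3$ and $\Lambda=\bigoplus_n(\Z/2)^3$. Let $\kappa$ be the image of the product of $\kappa_0$ and the Haar measure of $\prod_n(\Z/2)^2$ under the bijection
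\[
(y_n,s_n,t_n)_n\mapsto(y_n+s_nt_n,s_n,t_n)_n.
\]
This bijection preserves eventual equality. So $L^\infty(Y,\kappa)\rtimes\Lambda\cong M\ot R\cong M$. Put $A=L(\Lambda)=L^\infty(\hat\Lambda)$. The continuous characters of $Y$ normalize $A$ and generate $L^\infty(Y,\kappa)$, so $A$ is regular.

Let $\sigma$ be the Koopman representation of $\Lambda$ on $L^2(Y,\kappa)$. On $L^2(Y,\kappa)\otimes L^2(\hat\Lambda)$, the commutant of the crossed product is generated by $C(Y)\otimes1$ and the fields $z\mapsto z(\lambda)\sigma_\lambda$, $\lambda\in\Lambda$. By ergodicity, the fiber representations $\pi_z$, $z\in\hat\Lambda$, are irreducible. So $A$ is a masa. Moreover, $\pi_z\cong\pi_{z'}$ exactly when the character $\chi=zz'$ admits a measurable function $F\colon Y\to\mathbb T$ with $F(\,\cdot+\lambda)=\chi(\lambda)F$ for all $\lambda\in\Lambda$.

Write $\chi=(\chi_n)$. If $\chi_n=1$ for large $n$, we can take $F=\chi$. Conversely, suppose that $F$ exists. For $\kappa_0$-almost every $y$, the function $F_y(s,t)=F(y+st,s,t)$ is defined almost everywhere for the Haar measure. It depends on $(s_n,t_n)$ only through the factor $\chi_n(y_n+s_nt_n,s_n,t_n)$. If $\chi_n\neq1$, this factor is a nonconstant sign on four points. Averaging $F_y$ over $(s_n,t_n)$ then moves it by at least $\sqrt3/2$ in $L^2$. For a fixed function in $L^2$, this displacement tends to $0$ as $n\to\infty$. Hence $\chi_n=1$ for large $n$.

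So the Takesaki relation is eventual equality on $\hat\Lambda$ with its Haar measure, which is $\cR_0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Propositions \ref{necessary} and \ref{model} show that (i) and (iv) are equivalent, and that (iv) implies (iii) for the hyperfinite $\II_\infty$ factor. For a factor $M$ of type $\III$, take the tensor product of this masa with the one from Lemma \ref{typeIII}. The ambient factor is again $M$, and the Takesaki relation is $\cR\times\cR_0\times\cR_0\cong\cR\times\cR_0$. Clearly (iii) implies (ii).

Finally, assume (ii). By Proposition \ref{necessary}, there is a reduction $f$ of $\cR\times\cR_0$ to $\mathbb R^{\N}/\ell^2$ on a conull set. By Fubini's theorem, $x\mapsto f(x,z)$ is a reduction of $\cR$ on a conull set for almost every $z$. This gives (iv).
\end{proof}

\begin{proof}[Proof of Corollary D]
A nonatomic ergodic hyperfinite relation $\cR$ is the Takesaki relation of the Cartan subalgebra of the injective factor $L(\cR)$. It satisfies $\cR\cong\cR\times\cR_0$ by the theorems of Dye and Krieger \cite{Kr}. So (i) follows from Theorem B.

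For (ii), let $\cR$ be the relation constructed in Section \ref{sectionexample}. Taking $\cR_1=\cR_0$ in that section gives a regular masa of the hyperfinite $\II_\infty$ factor with Takesaki relation $\cR\times\cR_0$. By the proof of Theorem A, it does not generate the factor together with any one normalizing unitary.

Proposition \ref{model} gives a second regular masa with the same Takesaki relation. The ergodic p.m.p.\ relation $\cR$ contains an ergodic hyperfinite subrelation $\cS$ \cite[Theorem 3.5]{Ke}, and $\cS\times\cR_0$ is generated by one transformation. So the second masa does generate the factor together with one normalizing unitary. Hence the two masas are not conjugate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} G. Arzhantseva, E. Guentner and J. \v Spakula, Coarse non-amenability and coarse embeddings, \emph{Geom. Funct. Anal.} 22 (2012), 22--36.

\bibitem{Br} A. Brothier, The Takesaki equivalence relation for maximal abelian subalgebras, arXiv:1111.6846.

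\bibitem{Ch} S. Chakraborty, Classification of regular subalgebras of injective type III factors, arXiv preprint, April 2023.

\bibitem{Co} A. Connes, Classification of injective factors, \emph{Ann. of Math.} 104 (1976), 73--115.

\bibitem{CFW} A. Connes, J. Feldman and B. Weiss, An amenable equivalence relation is generated by a single transformation, \emph{Ergodic Theory Dynam. Systems} 1 (1981), 431--450.

\bibitem{Di} J. Dixmier, Sous-anneaux ab\'eliens maximaux dans les facteurs de type fini, \emph{Ann. of Math.} 59 (1954), 279--286.

\bibitem{DJK} R. Dougherty, S. Jackson and A. S. Kechris, The structure of hyperfinite Borel equivalence relations, \emph{Trans. Amer. Math. Soc.} 341 (1994), 193--225.

\bibitem{EW} G. A. Elliott and E. J. Woods, The equivalence of various definitions for a properly infinite von Neumann algebra to be approximately finite dimensional, \emph{Proc. Amer. Math. Soc.} 60 (1976), 175--178.

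\bibitem{Fa} I. Farah, A dichotomy for the Mackey Borel structure, arXiv:0908.1943.

\bibitem{FHM} J. Feldman, P. Hahn and C. C. Moore, Orbit structure and countable sections for actions of continuous groups, \emph{Adv. Math.} 28 (1978), 186--230.

\bibitem{FM} J. Feldman and C. C. Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras I, II, \emph{Trans. Amer. Math. Soc.} 234 (1977), 289--324 and 325--359.

\bibitem{Ha79} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has the metric approximation property, \emph{Invent. Math.} 50 (1979), 279--293.

\bibitem{HaOVW} U. Haagerup, Operator valued weights in von Neumann algebras I, \emph{J. Funct. Anal.} 32 (1979), 175--206.

\bibitem{Ha87} U. Haagerup, Connes' bicentralizer problem and uniqueness of the injective factor of type $\III_1$, \emph{Acta Math.} 158 (1987), 95--148.

\bibitem{Ke} A. S. Kechris, \emph{Global aspects of ergodic group actions}, Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

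\bibitem{Kr} W. Krieger, On ergodic flows and the isomorphism of factors, \emph{Math. Ann.} 223 (1976), 19--70.

\bibitem{Lu} M. Lupini, Solution to Dixmier's problem about spectra of $C^*$-algebras, arXiv:2609.26319.

\bibitem{Ma} T. Masuda, Classification of outer actions of discrete amenable groupoids on injective factors, \emph{J. Math. Soc. Japan} 74 (2022), 873--901.

\bibitem{Ni} T. Nishihara, Group actions on von Neumann algebras with compact open subgroups, arXiv:2608.27827.

\bibitem{Oc} A. Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. 1138, Springer, 1985.

\bibitem{PSV} S. Popa, D. Shlyakhtenko and S. Vaes, Classification of regular subalgebras of the hyperfinite $\II_1$ factor, \emph{J. Math. Pures Appl.} 140 (2020), 280--308.

\bibitem{Po} R. T. Powers, Representations of uniformly hyperfinite algebras and their associated von Neumann rings, \emph{Ann. of Math.} 86 (1967), 138--171.

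\bibitem{PS} R. T. Powers and E. St\o rmer, Free states of the canonical anticommutation relations, \emph{Comm. Math. Phys.} 16 (1970), 1--33.

\bibitem{PySz} T. Pytlik and R. Szwarc, An analytic family of uniformly bounded representations of free groups, \emph{Acta Math.} 157 (1986), 287--309.

\bibitem{Ta63} M. Takesaki, On the unitary equivalence among the components of decompositions of representations of involutive Banach algebras and the associated diagonal algebras, \emph{T\^ohoku Math. J.} 15 (1963), 365--393.

\bibitem{TaI} M. Takesaki, \emph{Theory of operator algebras I}, Springer, 1979.

\bibitem{Zh} Y. Zheng, A countable Borel equivalence relation strictly between $E_0$ and $\mathbb R^{\N}/l^1$, arXiv:2612.31785.

\end{thebibliography}

\end{document}
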